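# An Area Gap for Surface Group Representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The area of a representation of a closed surface group $\pi_1\Sigma$ in $\mathrm{PSL}(2,\mathbb C)$ is the infimum of the areas of equivariant surfaces in hyperbolic space. It never exceeds $2\pi|\chi(\Sigma)|$. We show that there is an absolute constant $\varepsilon>0$, independent of the genus, such that a representation of area greater than $2\pi|\chi(\Sigma)|-\varepsilon$ is faithful and discrete, unless it sends a simple closed curve to a rotation. This extends W. M. Goldman's criterion from Fuchsian to Kleinian groups. It answers, for representations of almost maximal area, Y. Minsky's question whether simple closed curves detect quasi-Fuchsian groups. It also yields an area version of the simple loop conjecture. We show that the rotations are a true exception, that the theorem fails in dimension $4$, and that a part of it holds in every symmetric space of rank one.

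## 1. Introduction

This article asks how far discreteness can be read off from a single number, the area of a representation.

Let $\Sigma$ be a closed oriented surface of genus at least $2$ and let $G:=\pi_1\Sigma$. By W. M. Goldman's theorem [Gol1], a representation of $G$ in $\mathrm{PSL}(2,\mathbb R)$ is faithful and discrete exactly when its signed area equals $\pm2\pi|\chi(\Sigma)|$. S. Anan'in and E. C. Bento Gonçalves [ABG] gave an elementary proof, with the aim of finding discreteness criteria that survive in higher dimensions. There the extremal case is rigid: a representation of maximal area preserves a plane [Tol], [DT1]. To reach other groups, one has to leave the maximum.

For $\mathrm{PSL}(2,\mathbb C)$, the expected criterion concerns simple closed curves. Denote by $\ell$ the translation length, and fix a hyperbolic metric on $\Sigma$. Y. Minsky [Min] asked whether a representation $\varrho$ has to be quasi-Fuchsian if, for some $c>0$,
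$$\ell(\varrho(\alpha))\ge c\,\ell(\alpha)\quad\text{for all simple closed curves }\alpha.\tag{1.1}$$
This is a counterpart of B. H. Bowditch's conjecture on punctured tori [Bow]. It is tied to the conjectural dynamics of the mapping class group [Gol2] and to the properness of energy [GWe]. For recent progress on real representations, see [DT2] and [Lin]. In some larger groups, conditions of this kind do not characterize the convex cocompact or Anosov representations [TWa], [Rem].

Our main notion is the *defect* $\operatorname{Def}\varrho$. It is the amount by which the area of $\varrho$ falls short of $2\pi|\chi(\Sigma)|$. It is nonnegative and invariant under the mapping class group. Unlike the signed area, it is not a topological invariant, so there is no integrality to produce a gap.

We prove that there is a gap nevertheless (Theorem 5.1). *If $\operatorname{Def}\varrho$ is less than an absolute constant, then either $\varrho:G\to\mathrm{PSL}(2,\mathbb C)$ is faithful and discrete or some simple closed curve is sent to a rotation through a small angle.* We assume no bound on the genus and no lower bound on the lengths of curves.

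This has two consequences. First, Minsky's question has an affirmative answer for representations of small defect (Corollary 5.3). Second, every map of $\Sigma$ to an orientable hyperbolic $3$-manifold that is not $\pi_1$-injective is homotopic to a map of area less than $2\pi|\chi(\Sigma)|-\varepsilon$ (Corollary 5.4). The simple loop conjecture for $3$-manifolds (see [Gab], [Cal]) predicts a loss of $4\pi$. Corollary 5.4 may also be compared with K. Uhlenbeck's theorem [Uhl] that a minimal surface with principal curvatures in $(-1,1)$ is $\pi_1$-injective. For least area surfaces, we replace the pointwise bound by an integral one.

We then determine the scope of the result. In every symmetric space of rank one, including the complex hyperbolic ones, a small defect implies (1.1) as soon as the simple closed curves are loxodromic (Theorem 5.5). It does not always imply discreteness. In real hyperbolic $4$-space, there are nondiscrete representations of arbitrarily small defect with all simple closed curves loxodromic (Theorem 6.1).

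The proof goes as follows. Over the thick part of $\Sigma$, a small defect makes the surface almost totally geodesic (Section 3). In a thin collar it gives no such information, because the middle of the collar carries almost no area. However, the two ends of the collar must stay far apart after any number of Dehn twists, since otherwise one could save area by joining them (Lemma 4.1). This controls the geodesics that cross the collar. A geodesic may also enter the collar and return to the same end. In dimension $3$, if such a geodesic came back close to its starting point, then the Dehn twists would bring the two ends together (Lemma 4.2). So, the simple curves control all the others.

We rely on the domination theorem of B. Deroin and N. Tholozan [DT1]. Saving area by cancelling a pair of collars appears, for real representations, in [Lin]. The lattices in Lemma 4.2 come from T. Jørgensen's examples of cyclic groups converging to a cusp of rank two [JMa].

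We do not settle Minsky's question or the simple loop conjecture in general. Our constant comes from a compactness argument and is not explicit.

## 2. Preliminaries

Let $Y$ be a symmetric space of noncompact type and rank one, normalized so that the maximum of its sectional curvature is $-1$. Denote by $\mathcal L$ the identity component of its isometry group. We write $\mathbb H^n$ for real hyperbolic space and $\mathbb D$ for the Poincaré disc. An isometry is *loxodromic* if its translation length is positive. A *rotation* is a nontrivial element of $\mathrm{PSL}(2,\mathbb C)$ with a fixed point in $\mathbb H^3$. Simple closed curves are always essential.

For a representation $\varrho:G\to\mathcal L$, put
$$\operatorname{Area}\varrho:=\inf_f\int_\Sigma\operatorname{Jac}f,\qquad\operatorname{Def}\varrho:=2\pi|\chi(\Sigma)|-\operatorname{Area}\varrho.$$
Here $f:\widetilde\Sigma\to Y$ runs over the $\varrho$-equivariant Lipschitz maps and $\operatorname{Jac}f\ge0$ is the two-dimensional Jacobian. By smoothing, one obtains the same infimum from smooth maps.

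**2.1. Theorem** [DT1, Theorem A]. *For every $\varrho:G\to\mathcal L$, there exist a free, discrete, cocompact action of $G$ on $\mathbb D$ by orientation-preserving isometries and a $\varrho$-equivariant $1$-Lipschitz map $f:\mathbb D\to Y$.*

We call such data a *model* of $\varrho$ and identify $\Sigma$ with $\mathbb D/G$. Since $\operatorname{Jac}f\le1$, we have $\operatorname{Def}\varrho\ge0$.

**2.2. Remark.** Let $U\subset\Sigma$ be a compact subsurface. Let $f'$ be an equivariant Lipschitz map that coincides with $f$ outside the preimage of $U$. Then $\operatorname{Area}\varrho\le\int_U\operatorname{Jac}f'+\operatorname{Area}(\Sigma\setminus U)$, that is,
$$\int_U\operatorname{Jac}f'\ge\operatorname{Area}U-\operatorname{Def}\varrho.$$
In Sections 3–5, the defect enters only through this inequality.

We need the following standard fact about broken geodesics.

**2.3. Lemma.** *For every $\varphi>0$, there exists $L(\varphi)\ge1$ with the following property. If all the segments of a broken geodesic in $Y$ have length at least $L(\varphi)$ and all its angles are at least $\varphi$, then the distance between its ends is at least half its length.*

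**Proof.** The bound on the angles bounds, in terms of $\varphi$, the Gromov product at each vertex of its two neighbours. Suppose that the segments are long compared with this bound. By induction, the four-point inequality of hyperbolicity then bounds the Gromov product at each vertex of the initial vertex and the next one. So, every segment increases the distance from the initial vertex by at least its length minus a constant depending only on $\varphi$ $\blacksquare$

We fix once and for all
$$L:=L(\pi/2),\qquad\delta:=e^{-L-1}.$$

Consider a model. If $1\ne\gamma\in G$ and $x\in\mathbb D$ is at distance $r$ from the axis of $\gamma$, then
$$\sinh\tfrac12d(x,\gamma x)=\sinh\tfrac12\ell(\gamma)\,\cosh r.\tag{2.4}$$
Put $m(x):=\min_{\gamma\ne1}d(x,\gamma x)$. It follows from (2.4) that
$$\sinh\tfrac12m(x')\ge e^{-d(x,x')}\sinh\tfrac12m(x).\tag{2.5}$$

For a primitive $\gamma\in G$ with $\ell(\gamma)<\delta$, define the *band* and the *wide band* of $\gamma$ as
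$$B(\gamma):=\{x\in\mathbb D\mid d(x,\gamma x)\le\delta\},\qquad W(\gamma):=\{x\in\mathbb D\mid d(x,\gamma x)\le1\}.$$
These sets are convex. The band is bounded by two curves equidistant from the axis, which we call its *sides*.

By the collar theorem [Bus, Chapter 4], $\gamma$ represents a simple closed curve, wide bands with different axes are disjoint, and $W(\gamma)/\langle\gamma\rangle$ is an annulus embedded in $\Sigma$. In particular, $m=\delta$ on the sides of a band. By (2.4), the distance from $B(\gamma)$ to the complement of $W(\gamma)$ is at least $\log(1/\delta)=L+1$.

**2.6. Remark.** If the axis of a simple closed curve $\alpha$ meets $B(\gamma)$, then it crosses the axis of $\gamma$ or coincides with it.

Indeed, otherwise the two axes are at some distance $r>0$. The axis of $\alpha$ does not cross its image under $\gamma$, so its projection to the axis of $\gamma$ has length at most $\ell(\gamma)$. This means that $\sinh r\,\sinh\frac12\ell(\gamma)\ge1$. By (2.4), the axis of $\alpha$ misses $W(\gamma)$.

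## 3. Limits of Models

In this section and the next, we deal with sequences of representations $\varrho_k:G_k\to\mathcal L$ such that $\operatorname{Def}\varrho_k\to0$. The genus may depend on $k$. We choose a model $f_k:\mathbb D\to Y$ of each $\varrho_k$.

Given points $x_k\in\mathbb D$, we can apply isometries of $\mathbb D$ and of $Y$ so that $x_k$ and $f_k(x_k)$ do not depend on $k$. After passing to a subsequence, the $f_k$'s converge locally uniformly to a $1$-Lipschitz map $f:\mathbb D\to Y$. We call it a *limit at* $x_k$.

**3.1. Lemma.** *If $m(x_k)$ is bounded away from $0$, then every limit $f$ at $x_k$ is an isometry onto a totally geodesic plane.*

**Proof.** By (2.5), every point of $\mathbb D$ is the centre of a closed disc $D$ such that some $t$-neighbourhood $D\cup N$ of $D$ embeds in $\mathbb D/G_k$ for all $k$. Here $N$ is an annulus of width $t$.

Let $h:D\to Y$ be a Lipschitz map equal to $f$ on $\partial D$. Extend $h$ over $N$ by sending $x$ to the point that lies the fraction $d(x,D)/t$ of the way along the segment from $f(x)$ to $f_k(x)$. The extension equals $f_k$ on the outer boundary of $N$. By the convexity of the distance in $Y$, its local Lipschitz constant on $N$ is at most
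$$1+t^{-1}\max_Nd(f,f_k)=1+o(1).$$
Inserting it equivariantly into $f_k$ and using Remark 2.2, we obtain
$$\int_D\operatorname{Jac}h+(1+o(1))\operatorname{Area}N\ge\operatorname{Area}D+\operatorname{Area}N-\operatorname{Def}\varrho_k.$$
Hence, $\int_D\operatorname{Jac}h\ge\operatorname{Area}D$.

Take $h=f$. Since $f$ is $1$-Lipschitz, its differential is isometric almost everywhere. Now, for an arbitrary $h$ as above,
$$\frac12\int_D|dh|^2\ge\int_D\operatorname{Jac}h\ge\operatorname{Area}D=\frac12\int_D|df|^2.$$
So, $f$ is a Lipschitz map that locally minimizes energy. Therefore, it is smooth and harmonic.

A harmonic isometric immersion is minimal. Its Gauss equation reads $-1=K-\frac12|\mathrm{II}|^2$, where $K\le-1$ is the curvature of $Y$ along the tangent plane and $\mathrm{II}$ is the second fundamental form. Thus, $\mathrm{II}=0$ and $f$ maps geodesics isometrically onto geodesics $\blacksquare$

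**3.2. Remark.** Applied to a constant sequence, Lemma 3.1 says that a representation of defect $0$ is Fuchsian on an invariant plane. This is the known extremal case [DT1]. For $Y=\mathbb D$, it contains Goldman's criterion, because the area is at least the absolute value of the signed area.

**3.3. Definition.** A *pinching sequence* is a sequence of models as above, together with primitive elements $\gamma_k\in G_k$ such that $\ell(\gamma_k)\to0$ and points $x_k\in\partial B(\gamma_k)$. We write $g_k:=\varrho_k(\gamma_k)$ and $y_k:=f_k(x_k)$.

**3.4. Lemma.** *Let $f$ be a limit at $x_k$ of a pinching sequence. After passing to a subsequence, the following holds.*

(1) *The $\gamma_k$'s converge to a parabolic isometry $\gamma$ of $\mathbb D$. Denote its fixed point by $\omega$. The perpendiculars from $x_k$ to the axes of the $\gamma_k$'s converge to a ray ending at $\omega$.*

(2) *The $g_k$'s converge to a parabolic isometry $g$ of $Y$ whose only fixed point in $\partial Y$ is $f(\omega)$. Moreover, $d(y_k,g_ky_k)\to\delta$.*

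(3) *If $z_k\in Y$, $d(z_k,g_kz_k)\le\delta$, and $d(y_k,z_k)\to\infty$, then $z_k\to f(\omega)$. The same holds in $\mathbb D$ with $\gamma_k,x_k,\omega$ in place of $g_k,y_k,f(\omega)$.*

**Proof.** The isometries $\gamma_k$ and $g_k$ move the base points by at most $\delta$. So, we can assume that $\gamma_k\to\gamma$ and $g_k\to g$. The isometry $\gamma$ has trace $\pm2$ and moves the base point by $\delta$, hence it is parabolic. Both fixed points of $\gamma_k$ tend to $\omega$. This proves (1).

By Lemma 3.1, $f$ is an isometry onto a plane, and $f\circ\gamma=g\circ f$. Therefore, $\ell(g)=0$ and $d(y_k,g_ky_k)\to\delta$. If $g$ fixed a point of $Y$, it would fix the projection of this point to the plane, which is impossible. So, $g$ is parabolic and has a unique fixed point at infinity. This proves (2).

In (3), every accumulation point of the $z_k$'s lies in $\partial Y$ and is fixed by $g$. The argument in $\mathbb D$ is the same $\blacksquare$

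## 4. Collars and Dehn Twists

**4.1. Lemma.** *In a pinching sequence, let $x'_k$ be any point on the side of $B(\gamma_k)$ opposite to that of $x_k$. Then $d\big(f_k(x_k),f_k(x'_k)\big)\to\infty$.*

**Proof.** Suppose that these distances are bounded along a subsequence. Then we can take limits at $x_k$ and at $x'_k$ using the same normalization in $Y$.

Let $c_k(t)$ and $c'_k(t)$ be the unit speed perpendiculars from $x_k$ and from $x'_k$ to the axis of $\gamma_k$. By Lemma 3.4, the curves $f_k\circ c_k$ and $f_k\circ c'_k$ converge to geodesic rays. Both rays end at the fixed point of the same parabolic isometry $g$. Asymptotic rays in $Y$ come arbitrarily close to each other. Hence, there are arbitrarily large $t,t'$ such that, for all large $k$,
$$d\big(f_k(c_k(t)),f_k(c'_k(t'))\big)<\tfrac16.$$

Let $S_k\subset B(\gamma_k)$ be the strip bounded by the curves equidistant from the axis that pass through $c_k(t)$ and $c'_k(t')$. Denote by $a_k$ and $a'_k$ the lengths of the boundary curves of the annulus $U_k:=S_k/\langle\gamma_k\rangle$. They converge to the lengths $a,a'>0$ of the closed horocycles at depths $t,t'$ in the limit cusps. We fix $t,t'$ so large that $a,a'<\frac16$.

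The distances $r_k,r'_k$ from these boundary curves to the axis tend to infinity. Therefore,
$$\operatorname{Area}U_k=a_k\tanh r_k+a'_k\tanh r'_k\to a+a'.$$

Parametrize the two boundary curves of $S_k$ with constant speed as $b_k(s)$ and $b'_k(s)$, $s\in\mathbb R$. We require that $b_k(0)=c_k(t)$, that $b'_k(0)=c'_k(t')$, and that $\gamma_k$ acts as $s\mapsto s+1$. There is a $\langle\gamma_k\rangle$-equivariant diffeomorphism $\mathbb R\times[0,1]\to S_k$ that sends $(s,0)$ to $b_k(s)$ and $(s,1)$ to $b'_k(s)$. It may involve an arbitrarily large twist, but area does not depend on the parametrization.

In the coordinates $(s,u)$, define $f'_k$ on $S_k$ by letting $u\mapsto f'_k(s,u)$ run with constant speed over the segment from $f_k(b_k(s))$ to $f_k(b'_k(s))$. For $s\in[0,1]$ and large $k$, this segment has length at most $\frac16+a_k+a'_k<\frac12$. By the convexity of the distance, $|\partial_sf'_k|\le\max(a_k,a'_k)$. Thus,
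$$\int_{U_k}\operatorname{Jac}f'_k\le\tfrac12(a_k+a'_k).$$

Extend $f'_k$ equivariantly to the translates of $S_k$, and by $f_k$ elsewhere. Remark 2.2 gives $\operatorname{Def}\varrho_k\ge\frac12(a+a')-o(1)$. A contradiction $\blacksquare$

The next lemma is the step that requires dimension $3$.

**4.2. Lemma.** *Let $Y=\mathbb H^3$. In a pinching sequence, suppose that no $g_k$ is a rotation. Let $x'_k$ lie on the same side of $B(\gamma_k)$ as $x_k$ and let $d(x_k,x'_k)\to\infty$. Then $d\big(f_k(x_k),f_k(x'_k)\big)\to\infty$.*

**Proof.** Suppose that the latter distances are bounded along a subsequence. The point $x'_k$ is within $\delta$ of some $\gamma_k^{n_k}x_k$. Hence, $|n_k|\to\infty$ and $d(y_k,g_k^{n_k}y_k)$ is bounded.

By Lemma 3.4, $d(y_k,g_ky_k)\to\delta$. In particular, $g_k\ne1$ for large $k$. A parabolic $g_k$ satisfies
$$\sinh\tfrac12d(y_k,g_k^{n}y_k)=|n|\sinh\tfrac12d(y_k,g_ky_k).$$
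Therefore, $g_k$ is loxodromic for large $k$.

For $\nu\in\mathbb C$, denote by $s_k(\nu)$ the screw motion about the axis of $g_k$ with translation $\operatorname{Re}\nu$ and angle $\operatorname{Im}\nu$. It moves a point at distance $r$ from the axis by the distance $d$ given by
$$\sinh^2\tfrac d2=\sinh^2\tfrac{\operatorname{Re}\nu}2\,\cosh^2r+\sin^2\tfrac{\operatorname{Im}\nu}2\,\sinh^2r.\tag{4.3}$$
Write $g_k=s_k(\lambda_k)$ with $\operatorname{Re}\lambda_k>0$ and $|\operatorname{Im}\lambda_k|\le\pi$. Since the $g_k$'s converge to a parabolic isometry, $\lambda_k\to0$.

Choose a point $x''_k$ on the other side of $B(\gamma_k)$ and put $y''_k:=f_k(x''_k)$. By Lemma 3.4 applied at $x''_k$, we also have $d(y''_k,g_ky''_k)\to\delta$. Let $r_k$ and $r''_k$ be the distances from $y_k$ and $y''_k$ to the axis of $g_k$. By (4.3), they tend to infinity, and both $|\lambda_k|e^{r_k}$ and $|\lambda_k|e^{r''_k}$ tend to $4\sinh\frac\delta2$. This has two consequences.

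* We have $r_k-r''_k\to0$. So, $d\big(y''_k,s_k(\mu_k)y_k\big)\to0$ for suitable $\mu_k\in\mathbb C$.
* For a sequence $\nu_k$ with $|\operatorname{Im}\nu_k|\le\pi$, the distance $d\big(y_k,s_k(\nu_k)y_k\big)$ is bounded if and only if $\nu_k=O(|\lambda_k|)$.

Consider the lattice $\Lambda_k:=\mathbb Z\lambda_k+2\pi i\,\mathbb Z$. Since $d(y_k,g_k^{n_k}y_k)$ is bounded, there are integers $q_k$ such that
$$\nu_k:=n_k\lambda_k-2\pi iq_k=O(|\lambda_k|).$$
From $|n_k|\to\infty$, we conclude that $q_k\ne0$ for large $k$. Since $\operatorname{Re}\lambda_k\ne0$, the vectors $\lambda_k,\nu_k\in\Lambda_k$ are linearly independent over $\mathbb R$. Both have length $O(|\lambda_k|)$. Hence, every point of $\mathbb C$ is within $O(|\lambda_k|)$ of $\Lambda_k$.

In particular, $\mu_k\equiv p_k\lambda_k+O(|\lambda_k|)$ modulo $2\pi i\,\mathbb Z$ for some integers $p_k$. Thus, the distance between $y''_k=f_k(x''_k)$ and $g_k^{p_k}y_k=f_k(\gamma_k^{p_k}x_k)$ is bounded. The points $x''_k$ and $\gamma_k^{p_k}x_k$ lie on opposite sides of $B(\gamma_k)$. This contradicts Lemma 4.1 $\blacksquare$

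**4.4. Definition.** Let $\sigma:\mathbb R\to\mathbb D$ be a unit speed geodesic whose intersection with a band $B(\gamma)$ is a compact segment $\sigma[t,t']$. We call this segment a *passage* through $B(\gamma)$. The passage is *admissible* in either of two cases:

* its ends lie on opposite sides of the band;
* $Y=\mathbb H^3$ and $\varrho(\gamma)$ is not a rotation.

**4.5. Proposition.** *Given $Y$ and $\theta>0$, there exist $T>0$, $\ell_0\in(0,\delta)$, and $\varepsilon_1>0$ such that the following holds in every genus. Let $f$ be a model of $\varrho$, where $\operatorname{Def}\varrho<\varepsilon_1$, and let $\gamma$ be primitive with $\ell(\gamma)<\ell_0$.*

(1) *We have $\varrho(\gamma)\ne1$. If $Y=\mathbb H^3$ and $\varrho(\gamma)$ is a rotation, then its angle is less than $\theta$.*

(2) *Let $\sigma[t,t']$ be an admissible passage through $B(\gamma)$ with $t'-t\ge T$. Then $d\big(f\sigma(t),f\sigma(t')\big)\ge L$. For every $u\in[L+1,2L+2]$, the angle at $f\sigma(t)$ between $f\sigma(t-u)$ and $f\sigma(t')$ is at least $\pi/2$.*

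**Proof.** Otherwise, there are counterexamples with $T=k$ and with $\ell_0,\varepsilon_1<1/k$. If (1) fails infinitely often, we contradict the convergence of the $g_k$'s to a parabolic isometry in Lemma 3.4.

Suppose that (2) fails infinitely often. Parametrize the passages as $\sigma_k[0,t'_k]$, so that $t'_k\to\infty$. Take a limit $f$ at $x_k:=\sigma_k(0)$. By Lemmas 4.1 and 4.2, the points $z_k:=f_k\sigma_k(t'_k)$ satisfy $d(y_k,z_k)\to\infty$. In particular, $d(y_k,z_k)\ge L$ for large $k$.

Since $d(z_k,g_kz_k)\le\delta$, Lemma 3.4 (3) gives $z_k\to f(\omega)$. Similarly, $\sigma_k(t'_k)\to\omega$, so the $\sigma_k$'s converge to a geodesic ending at $\omega$. The map $f$ sends this geodesic isometrically to a geodesic ending at $f(\omega)$. Hence, the angles in (2) tend to $\pi$, uniformly in $u$. A contradiction $\blacksquare$

Reversing $\sigma$ gives the same bound for the angle at the other end of the passage. Also, the proposition remains valid when $\ell_0$ is decreased.

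## 5. The Gap Theorem

Recall that $\varrho:G\to\mathcal L$ is *convex cocompact* if its orbit maps are quasi-isometric embeddings. For $Y=\mathbb H^3$, this means that $\varrho$ is quasi-Fuchsian. This section is devoted to the

**5.1. Theorem.** *For every $\theta>0$, there exists $\varepsilon>0$ with the following property. Let $\Sigma$ be a closed oriented surface of any genus at least $2$ and let $\varrho:\pi_1\Sigma\to\mathrm{PSL}(2,\mathbb C)$ satisfy*
$$\operatorname{Area}\varrho>2\pi|\chi(\Sigma)|-\varepsilon.$$
*Then exactly one of the following holds:*

* *$\varrho$ is quasi-Fuchsian;*
* *$\varrho$ is faithful and discrete and sends some simple closed curve to a parabolic isometry;*
* *$\varrho$ sends some simple closed curve to a rotation through a nonzero angle less than $\theta$.*

We first choose the constants, for an arbitrary $Y$. Take $T,\ell_0,\varepsilon_1$ from Proposition 4.5. Call a primitive $\gamma$ *short* if $\ell(\gamma)<\ell_0$. Call a passage *deep* if it goes through the band of a short element and has length at least $T$.

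Every point $x$ outside the interiors of the bands of short elements satisfies $m(x)\ge\ell_0$. By (2.5), there is $\kappa=\kappa(\ell_0,T)>0$ such that $m\ge\kappa$ within distance $T$ of such a point.

By Lemma 3.1, there exists $\varepsilon\in(0,\varepsilon_1)$, independent of the genus, such that every model with $\operatorname{Def}\varrho<\varepsilon$ has the following property.

$(*)$ Let $\sigma$ be a unit speed geodesic with $m(\sigma(0))\ge\kappa$, and let $u,u'\in[L+1,2L+2]$. Then $f\sigma(-u)$ and $f\sigma(u')$ are at distance at least $L$ from $f\sigma(0)$, and the angle between them at $f\sigma(0)$ is at least $\pi/2$.

Indeed, a sequence of counterexamples with defects tending to $0$ would have a limit at $\sigma(0)$ that is not an isometry onto a plane.

**5.2. Lemma.** *Let $\operatorname{Def}\varrho<\varepsilon$. Let $x,x'\in\mathbb D$ lie outside the wide bands of short elements, with $d(x,x')\ge L+1$. Suppose that all the deep passages contained in $[x,x']$ are admissible. Then there is a subdivision $x=x_0,x_1,\dots,x_N=x'$ of $[x,x']$ into deep passages and segments of length at most $2L+2$ such that*
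$$d\big(f(x_{j-1}),f(x_j)\big)\ge L\ \text{ for all }j,\qquad d\big(f(x),f(x')\big)\ge\frac12\sum_{j=1}^Nd\big(f(x_{j-1}),f(x_j)\big).$$
*If all the short elements have loxodromic images, then $d\big(f(x),f(x')\big)\ge c\,d(x,x')$, where $c>0$ depends only on the model.*

**Proof.** Remove the deep passages from $[x,x']$. The wide bands are disjoint, and each band is at distance at least $L+1$ from the complement of its wide band. So, every remaining segment has length at least $L+1$. Cut it into pieces with lengths in $[L+1,2L+2]$.

A vertex of this subdivision either lies outside the interiors of the bands of short elements or belongs to a passage of length less than $T$. Hence, $m\ge\kappa$ at all the vertices.

Consider the broken geodesic with vertices $f(x_j)$. By $(*)$ and Proposition 4.5 (2), its segments have length at least $L$. No two deep passages are adjacent. So, the angle at an end of a deep passage is at least $\pi/2$ by Proposition 4.5 (2), and every other angle is at least $\pi/2$ by $(*)$. It remains to apply Lemma 2.3.

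For the last assertion, note that the short elements form finitely many conjugacy classes and that $\langle\gamma\rangle$ acts cocompactly on $B(\gamma)$. If $\varrho(\gamma)$ is loxodromic, then $f|_{B(\gamma)}$ is a quasi-isometric embedding. Together with the lower bound $L$, this gives
$$d\big(f(x_{j-1}),f(x_j)\big)\ge2c\,d(x_{j-1},x_j)$$
for all $j$ and a suitable $c>0$ $\blacksquare$

**Proof of Theorem 5.1.** The three cases exclude each other. Indeed, a discrete torsion-free group contains no rotations, and a quasi-Fuchsian group contains no parabolic isometries.

If the image of some short element is a rotation, we are in the third case by Proposition 4.5 (1). Suppose that this does not happen. Then every passage through the band of a short element is admissible. By Proposition 4.5 (1), the image of every short element is parabolic or loxodromic.

Fix $x\in\mathbb D$ outside the wide bands of short elements. Lemma 5.2 applies to $[x,hx]$ for all but finitely many $h\in G$. If all the short elements have loxodromic images, the orbit map is a quasi-isometric embedding. So, $\varrho$ is quasi-Fuchsian.

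Suppose now that some short element has a parabolic image. Let $d\big(f(x),\varrho(h)f(x)\big)\le R$. The subdivision of $[x,hx]$ then has at most $2R/L$ pieces, and the ends of each piece have images at distance at most $2R$.

For a short $\gamma$, the group $\langle\gamma\rangle$ acts cocompactly on $B(\gamma)$ and, via $\varrho$, properly on $\mathbb H^3$. Therefore, the lengths of the deep passages in $[x,hx]$ are bounded in terms of $R$ and the model. Hence, $d(x,hx)$ is bounded, and only finitely many $h$ are possible. Thus, $G$ acts properly on $\mathbb H^3$. Since $G$ is torsion-free, $\varrho$ is faithful and discrete $\blacksquare$

Fixing, say, $\theta=1$, we obtain an absolute constant $\varepsilon$ and the

**5.3. Corollary.** *Let $\varrho:G\to\mathrm{PSL}(2,\mathbb C)$ satisfy $\operatorname{Def}\varrho<\varepsilon$. Then the following statements are equivalent:*

* *$\varrho$ is quasi-Fuchsian;*
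* *$\varrho$ satisfies* (1.1);
* *all simple closed curves have loxodromic images* $\blacksquare$

**5.4. Corollary.** *There exists an absolute constant $\varepsilon'>0$ with the following property. Let $M$ be a complete orientable hyperbolic $3$-manifold. Every map $\Sigma\to M$ that is not $\pi_1$-injective is homotopic to a map of area less than $2\pi|\chi(\Sigma)|-\varepsilon'$. In particular, an immersion of least area in its homotopy class is $\pi_1$-injective if $\int_\Sigma|\mathrm{II}|^2\le2\varepsilon'$.*

**Proof.** The induced representation $\varrho$ is not faithful, and its image contains no rotations. By Theorem 5.1, $\operatorname{Def}\varrho\ge\varepsilon$. The $\varrho$-equivariant maps descend to maps in the given homotopy class, so we can take $\varepsilon':=\varepsilon/2$. By the Gauss–Bonnet theorem, the area of a minimal immersion equals $2\pi|\chi(\Sigma)|-\frac12\int_\Sigma|\mathrm{II}|^2$. This gives the last assertion $\blacksquare$

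Without Lemma 4.2, the same argument yields the following result. In the complex hyperbolic case, our normalization gives curvature $-1$ to the real planes, and our area is the Riemannian one, not the Toledo invariant.

**5.5. Theorem.** *Let $Y$ be any symmetric space of noncompact type and rank one, and let $\varrho:G\to\mathcal L$. The constants below do not depend on the genus.*

(1) *There exists $\varepsilon(Y)>0$ such that $\operatorname{Def}\varrho<\varepsilon(Y)$ implies the following. No simple closed curve lies in the kernel of $\varrho$. The simple closed geodesics with nonloxodromic images are pairwise disjoint. If there are none, then $\varrho$ satisfies* (1.1).

(2) *For every $s>0$, there exists $\varepsilon(Y,s)>0$ such that $\varrho$ is convex cocompact whenever $\operatorname{Def}\varrho<\varepsilon(Y,s)$ and $\ell(\varrho(\alpha))\ge s$ for all simple closed curves $\alpha$.*

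**Proof.** (1) The short curves are pairwise disjoint, and they have nontrivial images by Proposition 4.5 (1). Let $\alpha$ be a simple closed curve that is not short. Its axis contains a point $x$ outside the wide bands of short elements. By Remark 2.6, all the passages along this axis are admissible.

Apply Lemma 5.2 to $[x,\alpha^nx]$. For a fixed $\alpha$, the passages have bounded length, so the number of pieces grows linearly in $n$. Hence, $\varrho(\alpha)$ is loxodromic.

If all the short elements have loxodromic images, Lemma 5.2 gives $\ell(\varrho(\alpha))\ge c\,\ell(\alpha)$. Decreasing $c$ takes care of the finitely many short curves. Finally, the validity of (1.1) does not depend on the hyperbolic metric chosen on $\Sigma$.

(2) Choose $\ell_0\le s$ before choosing $\kappa$ and $\varepsilon$. Since $f$ is $1$-Lipschitz, $\ell(\gamma)\ge\ell(\varrho(\gamma))$ for all $\gamma$, so there are no short elements. Lemma 5.2 now applies to all sufficiently long segments $\blacksquare$

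## 6. Rotations and Dimension Four

We show that the rotations cannot be removed from Theorem 5.1 and that the theorem does not extend to $\mathbb H^4$.

**6.1. Theorem.** *Let $\Sigma$ have genus $2$ and let $\varepsilon>0$.*

(1) *There exists a nondiscrete representation $\varrho:G\to\mathrm{PSL}(2,\mathbb C)$ with $\operatorname{Def}\varrho<\varepsilon$.*

(2) *There exists a nondiscrete representation $\varrho:G\to\operatorname{Isom}^+\mathbb H^4$ with $\operatorname{Def}\varrho<\varepsilon$ that sends all simple closed curves to loxodromic isometries.*

View $\Sigma$ as the double of a pair of pants $P$ along its boundary curves $\gamma_1,\gamma_2,\gamma_3$. Write $\pi_1P=\langle c_1,c_2,c_3\mid c_3c_2c_1=1\rangle$.

Let $\tau:\pi_1P\to\operatorname{Isom}^+\mathbb H^n$ be a representation and let $z_i$ be an isometry commuting with $g_i:=\tau(c_i)$. Take the flat $\mathbb H^n$-bundle given by $\tau$ over each copy of $P$, and glue the two bundles along $\gamma_i$ by $z_i$. We obtain a representation $\varrho$ of $G$.

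A closed curve crosses $\gamma_1\cup\gamma_2\cup\gamma_3$ an even number of times. So, $\varrho$ preserves orientation if the $z_i$'s all preserve it or all reverse it.

Fix a plane $\Pi\subset\mathbb H^n$ and a point $o\in\Pi$. Isometries of $\Pi$ are extended to $\mathbb H^n$ trivially in the normal directions. Let $\tau_\infty$ be the holonomy on $\Pi$ of the complete thrice-punctured sphere.

**6.2. Lemma.** *Let $\varrho_k$ be obtained as above from $\tau_k$ and $z_{i,k}$. Suppose that $\tau_k\to\tau_\infty$ and that*
$$D_k:=\inf\big\{d(o,g_{i,k}^pz_{i,k}\,o)\mid i=1,2,3,\ p\in\mathbb Z\big\}\to\infty.$$
*Then $\operatorname{Def}\varrho_k\to0$. Moreover, for large $k$, every simple closed curve $\alpha$ satisfies*
$$\ell(\varrho_k(\alpha))\ge\tfrac13D_k\sum_{j=1}^3i(\alpha,\gamma_j),\tag{6.3}$$
*where $i(\cdot,\cdot)$ is the geometric intersection number.*

**Proof.** Put $\alpha$ in minimal position. The $\gamma_j$'s cut it into $N:=\sum_ji(\alpha,\gamma_j)$ essential simple arcs, and we can assume that $N>0$. Up to sliding the ends along the boundary, $P$ contains only finitely many such arcs. Hence, $\varrho_k(\alpha)$ is conjugate to a product $h_1\dots h_N$, where
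$$h_j=\tau_k(v_j)u_j,\qquad u_j=g_{i_j,k}^{p_j}z_{i_j,k}^{\pm1},$$
and the $v_j$'s belong to a fixed finite subset of $\pi_1P$. Denote by $\xi_i$ the fixed point of $\tau_\infty(c_i)$. Since the arcs are essential, $\tau_\infty(v_j)\xi_{i_j}\ne\xi_{i_{j-1}}$ (the indices $j$ are modulo $N$).

The isometry $g_{i_j,k}$ commutes with $u_j$, so it moves $u_j^{\pm1}o$ exactly as far as it moves $o$. Also, $d(o,u_j^{\pm1}o)\ge D_k$. As in Lemma 3.4 (3), it follows that $u_j^{\pm1}o\to\xi_{i_j}$, uniformly in $p_j$. Therefore, $h_{j-1}^{-1}o$ and $h_jo$ tend to the distinct points $\xi_{i_{j-1}}$ and $\tau_\infty(v_j)\xi_{i_j}$.

So, for large $k$, the periodic broken geodesic with vertices $h_1\dots h_jo$ has angles bounded below and segments of length at least $D_k-O(1)$. Both bounds are independent of $\alpha$. Lemma 2.3 implies (6.3).

Now we estimate the area. Take a smooth $\varrho_k$-equivariant map of area less than $\operatorname{Area}\varrho_k+1/k$. Add to its pullback metric a small multiple of a fixed metric on $\Sigma$. We obtain a Riemannian metric of area at most $\operatorname{Area}\varrho_k+2/k\le E:=4\pi+2$ for which the map is $1$-Lipschitz. Let $X_k$ be the corresponding conformal structure. The energy of the map on $X_k$ is at most $\operatorname{Area}\varrho_k+2/k$.

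The extremal lengths on $X_k$ satisfy $\operatorname{Ext}\alpha\ge\ell(\varrho_k(\alpha))^2/E$. By [GMa],
$$\operatorname{Ext}\gamma_j=\sup_\alpha\frac{i(\alpha,\gamma_j)^2}{\operatorname{Ext}\alpha},$$
the supremum being taken over simple closed curves. Thus, (6.3) gives $\operatorname{Ext}\gamma_j\le9E/D_k^2\to0$. The hyperbolic length of $\gamma_j$ on $X_k$ is at most $\pi\operatorname{Ext}\gamma_j$ [Mas]. Hence, each of the two geodesic pairs of pants in $X_k$ converges to the thrice-punctured sphere.

For large $k$, the representation $\varrho_k$ has no fixed point at infinity. So, there is an equivariant harmonic map on $X_k$ that minimizes energy [Lab]. Consider these maps on one of the pairs of pants.

The energies are bounded and the target is nonpositively curved. By the standard interior gradient estimate, the maps are uniformly Lipschitz on compact subsets of the limit surface. The image of a base point is therefore moved boundedly by the $\tau_k(c_i)$'s. It stays in a bounded set, because $\tau_\infty$ has no fixed point at infinity. Hence, a subsequence converges to a $\tau_\infty$-equivariant map of finite energy. Composing it with the orthogonal projection to $\Pi$, we obtain a self-map $w$ of the thrice-punctured sphere that has no larger energy and induces the identity on the fundamental group.

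Since the energy is finite, each cusp contains arbitrarily deep horocycles with arbitrarily short images under $w$. Such an image lies deep in the same cusp and winds once around it. So, $w$ has degree $1$ over every compact set and is surjective. Its energy is at least its area, which is at least $2\pi$.

Adding the contributions of the two pairs of pants and using the lower semicontinuity of energy, we obtain $\liminf\operatorname{Area}\varrho_k\ge4\pi=2\pi|\chi(\Sigma)|$ $\blacksquare$

**Proof of Theorem 6.1.** Take triples of geodesics in $\Pi$ that converge to the sides of an ideal triangle. We require that two of the geodesics meet, at a point $a_k$, at an angle that is an irrational multiple of $\pi$, and that the third is ultraparallel to both. The pairwise products of the reflections in these geodesics define representations $\tau_k^0\to\tau_\infty$.

In $\tau_k^0$, the isometry $g_1$ is a rotation of infinite order about $a_k$, while $g_2$ and $g_3$ are translations. The distances from $o$ to the axes of $g_2$ and $g_3$ tend to infinity. The image of $\tau_k^0$ is nonelementary and nondiscrete, hence dense in $\operatorname{Isom}^+\Pi$.

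(1) Let $n=3$ and $\tau_k:=\tau_k^0$. Let $z_1$ be the translation by $k$ along the geodesic orthogonal to $\Pi$ at $a_k$. Projecting to this geodesic, we see that $d(o,g_1^pz_1o)\ge k$.

For $i=2,3$, let $z_i$ be the half-turn about the axis of $g_i$. This axis separates $o$ from $g_i^pz_io$ in $\Pi$. So, $D_k\to\infty$ and Lemma 6.2 applies.

(2) Let $n=4$. The rotation $g_1$ fixes pointwise the plane $Q$ orthogonal to $\Pi$ at $a_k$. Take a geodesic $A\subset Q$ at distance $k$ from $a_k$. Define $\tau_k$ by composing $g_1$ with the translation along $A$ by a small $t_k>0$, keeping $g_2$, and finding $g_3$ from the relation. For small $t_k$, all three $g_i$'s are loxodromic and $\tau_k\to\tau_\infty$.

Let $z_1$ be the reflection in the hyperplane that is orthogonal to $Q$ and meets $Q$ along $A$. For $i=2,3$, let $z_i$ fix the axis of $g_i$ pointwise and act as $-1$ on its normal spaces. Each $z_i$ commutes with $g_i$ and reverses orientation.

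The projections of $o$ and $g_1^pz_1o$ to $Q$ lie on opposite sides of $A$, at distance $k$ from it. Hence, $d(o,g_1^pz_1o)\ge2k$. The case $i=2$ is as in (1).

Let $\phi$ be the angle of the rotational part of $g_3$. For a fixed $k$, the ratio $\phi/\ell(g_3)$ tends to $0$ with $t_k$. If $|p|\phi\le\pi/2$, then the perpendiculars from the axis of $g_3$ to $o$ and to $g_3^pz_3o$ make an angle of at least $\pi/2$ after parallel transport along the axis. In this case, $d(o,g_3^pz_3o)$ is at least the distance from $o$ to the axis. If $|p|\phi>\pi/2$, then
$$d(o,g_3^pz_3o)\ge|p|\,\ell(g_3)\ge\frac{\pi\,\ell(g_3)}{2\phi}\ge k$$
for small $t_k$. Thus, $D_k\to\infty$.

By Lemma 6.2, $\operatorname{Def}\varrho_k\to0$. Every simple closed curve either is one of the $\gamma_j$'s or crosses one of them. By (6.3), its image is loxodromic for large $k$.

Finally, since $\tau_k^0$ has dense image in $\operatorname{Isom}^+\Pi$, this image contains two loxodromic isometries without common fixed points that move $o$ by less than the Margulis constant of $\mathbb H^4$. For small $t_k$, the same holds for $\tau_k$. Two such isometries do not generate a virtually nilpotent group. By the Margulis lemma, $\tau_k$ is not discrete, and neither is $\varrho_k$ $\blacksquare$

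**6.4. Remark.** The orthogonal projection $\mathbb H^n\to\mathbb H^4$ does not increase area. So, Theorem 6.1 (2) holds in $\mathbb H^n$ for all $n\ge4$. By Theorem 5.5, these nondiscrete representations satisfy (1.1) once their defect is small enough.
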